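\documentclass{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Ex}{\mathbb E}

\begin{document}

\title[Monotone paths and simplex pivots]{A bound of $n^{O(\sqrt{\log d})}$ for monotone paths\\ and simplex pivots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From any feasible basis of a bounded linear program with $d$ variables and $n$ inequalities, an optimal basis can be reached in $n^{O(\sqrt{\log d})}$ simplex pivots. The same bound holds for the monotone diameter of a $d$-dimensional polyhedron with $n$ facets.
\end{abstract}

\maketitle

Let $P=\{z\in\mathbb R^d: Az\le b\}$ be given by $n$ inequalities, with $A$ of rank $d$, and let $c$ be a linear function that is bounded above on $P$. A path in the graph of $P$ is \emph{monotone} if $c$ increases strictly along each of its edges. Write $H(d,n)$ for the least $h$ such that, for all $P$ and $c$, every vertex is joined to a maximum of $c$ by a monotone path of length at most $h$. Every vertex is the unique maximum of some $c$, so $H(d,n)$ is at least the largest diameter $\Delta(d,n)$ of these graphs. Logarithms are to base $2$.

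The simplex algorithm follows monotone paths, but it works with bases. A \emph{basis} is a set of $d$ inequalities with independent rows. It is \emph{feasible} if the point where they are all tight lies in $P$. The function $c$ is a unique linear combination of the rows of a basis, and a feasible basis is \emph{optimal} if all the coefficients are nonnegative. A \emph{simplex pivot} passes from one feasible basis to another by exchanging a single inequality, where the discarded inequality has a negative coefficient. If $P$ is degenerate, a pivot may leave the vertex unchanged.

In 1970 Larman \cite{La} proved $\Delta(d,n)\le 2^{d-3}n$. Hirsch's conjectured bound $n-d$ was refuted for monotone paths in polytopes by Todd \cite{T1} in 1980, and for arbitrary paths in polytopes by Santos \cite{Sa} in 2012. In 1992 Kalai and Kleitman \cite{KK} proved $\Delta(d,n)\le n^{\log d+2}$, and Kalai \cite{K1} proved $H(d,n)\le n^{\log d+O(1)}$; see also \cite{K2} and \cite[\S3.3]{Z}. The bound on $\Delta$ was refined by Todd \cite{T2}, by Sukegawa \cite{Su}, and by Liu, Ge and Ye \cite{LGY}. As far as I know, the order of the exponent in Kalai's bound on $H$ has not been improved.

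In 2026 OpenAI announced polytopes of superpolynomial diameter (see \cite{CW}) and a strongly polynomial algorithm for linear programming (see \cite{SP}). By the first of these results, no pivot rule takes polynomially many steps on all programs, although polynomial sequences of pivots do exist for $0/1$-polytopes \cite{Sn}. What remains is to determine how many pivots a linear program can require.

This paper lowers the exponent in Kalai's bound from $\log d$ to $O(\sqrt{\log d})$. The proof is self-contained. It shows only that short sequences of pivots exist: I do not know how to find them in comparable time, and I do not know whether the exponent is best possible.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for $n\ge d\ge2$, an optimal basis can be reached from every feasible basis by at most $n^{C\sqrt{\log d}}$ simplex pivots. In particular,
\[
H(d,n)\le n^{C\sqrt{\log d}}.
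\]
\end{theorem}

We use only one property of linear programs, which is the basis of Kalai's abstract objective functions \cite{K2}. A \emph{system} consists of a family $\F$ of subsets of an $n$-element set, each of size at most $d$, a function $\varphi$ from $\F$ to a linearly ordered set, and a directed graph on $\F$ along whose arcs $\varphi$ increases strictly. Put $\F_S=\{B\in\F:B\supseteq S\}$, and call the members of $\F_S$ that maximize $\varphi$ on it \emph{$S$-optimal}. We require, for every $S$:
\begin{equation}\label{ax}
\text{each $B\in\F_S$ that is not $S$-optimal has an arc to a member of $\F_S$.}
\end{equation}
The directed distances from a fixed start to the members of $\F_S$ need not form an interval. For this reason the connected layer families of \cite{EHRR}, which serve for undirected paths, do not describe this setting.

\begin{theorem}\label{sys}
Let $\beta=\lfloor\sqrt{\log d}\rfloor+1$. In a system, every member is joined to an $\emptyset$-optimal member by a directed path of length at most $2(2^\beta n)^{1336\beta}$.
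\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{sys}]
Let $B_0$ be a feasible basis. Number the inequalities so that those of $B_0$ come last, and replace $b_i$ by $b_i+t^i$ for a small $t>0$. In the perturbed polyhedron exactly $d$ inequalities are tight at each vertex. The basis $B_0$ is still feasible, and every feasible basis of the perturbed program is feasible for the original one.

Let $\F$ be the family of feasible bases of the perturbed program, let $\varphi$ be the value of $c$ at the corresponding vertex, and let the arcs be the improving edges. A nonempty $\F_S$ is the vertex set of a face on which $c$ is bounded above, so \eqref{ax} holds. The coefficients of $c$ in a basis do not depend on $b$. Hence each arc is a simplex pivot of the original program, and each $\emptyset$-optimal member is an optimal basis. Since $n\ge d\ge2$, the bound of Theorem \ref{sys} is $n^{O(\sqrt{\log d})}$. Finally, a simplex pivot either keeps the vertex of $P$ or moves it along an edge on which $c$ increases strictly. This gives the bound on $H$.
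\end{proof}

The plan of the proof of Theorem \ref{sys} comes from \cite{KK} and \cite{K1}. There one looks for a facet that is quickly reached from the start and whose best vertex is high. Each such facet costs two problems with half as many facets, and this happens up to $d$ times. Here we fix a whole random set of facets at each step, and $2^{O(\beta)}$ steps are enough. To make this possible, we keep track of the numbers of faces of several different sizes.

A \emph{complex} is a family of sets, called its faces, that is closed under taking subsets. Its vertices are the elements of its faces. For a complex $K$ and a set $Y$, let $\operatorname{def}_K(Y)$ be the least number of elements whose removal from $Y$ leaves a face of $K$. Let $Y\sim X(y)$ mean that $Y$ contains each element of $X$ independently with probability $y$.

The first lemma says that a complex with many large faces contains a large set whose random subsets are nearly faces. It combines the usual deletion argument for minimum degree with a pigeonhole argument of the kind used in correlation rounding \cite{RT}.

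\begin{lemma}\label{block}
Let $k,q$ be positive integers and $0<\varepsilon\le1$. Let $K$ be a complex with at most $x$ vertices and more than $(\varepsilon x/k)^k$ faces of size $k$. Put $y=k/(8qx)$. Then $y\le1$, and there is a set $X$ of vertices of $K$ such that
\[
|X|\ge\varepsilon^2x/30
\qquad\text{and}\qquad
\Ex\operatorname{def}_K(Y)\le 2yx/q\quad\text{for }Y\sim X(y).
\]
\end{lemma}

\begin{proof}
Since $K$ has a face of size $k$, we have $k\le x$ and so $y\le1$. Put $s=\varepsilon^2x/30$. Start with the family of all faces of size $k$. As long as some set $T$ with $|T|\le k/2$ lies in a member of the family, and the members containing $T$ cover fewer than $s$ elements outside $T$, delete these members. Each $T$ is used at most once, so the number of deleted members is at most
\[
\sum_{j\le k/2}\frac{x^j}{j!}\,\frac{s^{k-j}}{(k-j)!}
\le\frac{2^k(xs)^{k/2}}{k!}
\le\Bigl(\frac{2e\sqrt{xs}}{k}\Bigr)^k
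\le\Bigl(\frac{\varepsilon x}{k}\Bigr)^k .
\]
Some members therefore survive. Let $K'\subseteq K$ be the complex they generate. For $T\in K'$ put $V(T)=\{v\notin T:T\cup\{v\}\in K'\}$. This set shrinks as $T$ grows, and $|V(T)|\ge s$ whenever $|T|\le k/2$.

We grow a random face of $K'$ in $q$ rounds, starting from $T_0=\emptyset$. In round $i$ take $Y_i\sim V(T_{i-1})(y)$ and go through $V(T_{i-1})$ in a fixed order. Add an element to the current face if it belongs to $Y_i$ and the result is in $K'$. Let $T_i$ be the face at the end of the round, and put $\delta_i=|V(T_{i-1})|-|V(T_i)|$.

Call an element blocked if, when its turn comes, adding it would not give a face of $K'$. Whether an element is blocked is independent of its own membership in $Y_i$, and no blocked element is in $V(T_i)$. The unblocked elements of $Y_i$ form a face. Hence
\[
\Ex[\operatorname{def}_K(Y_i)\mid T_{i-1}]\le y\,\Ex[\delta_i\mid T_{i-1}].
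\]
The $\delta_i$ are nonnegative and their sum is at most $x$, so $\Ex\delta_i\le x/q$ for some $i$. By Markov's inequality, $\Ex[\delta_i\mid T_{i-1}]\le2x/q$ with probability at least $1/2$. Also $\Ex|T_{i-1}|\le qyx=k/8$, so $|T_{i-1}|\le k/2$ with probability at least $3/4$. Choose a value $T$ of $T_{i-1}$ with both properties, and take $X=V(T)$.
\end{proof}

From now on a system is fixed. For $B\in\F_S$, let $\B(S,B,r)$ be the set of members that can be reached from $B$ by at most $r$ arcs inside $\F_S$. Let $K(S,B,r)$ be the complex generated by the sets $G\setminus S$ with $G\in\B(S,B,r)$. Say that $(S,B)$ is \emph{solved within $r$} if $\B(S,B,r)$ contains an $S$-optimal member. Say that $r$ \emph{suffices} for a class of complexes if $(S,B)$ is solved within $r$ whenever $K(S,B,r)$ belongs to the class.

For real $x>0$, let $g(x)$ be the least $r$ that suffices for the complexes with at most $x$ vertices. By \eqref{ax}, $g(x)\le|\F|$. If $K(S,B,1)$ has no vertices, then $B=S$ and $B$ has no arc into $\F_S$, so $B$ is $S$-optimal. Thus $g(x)\le1$ for $x<1$. We shall prove that
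\begin{equation}\label{rec}
g(x)+1\le2^{1336\beta^2}\bigl(g(x/2^\beta)+1\bigr)\qquad(x\ge1).
\end{equation}

Fix $x\ge1$, and set
\[
\varepsilon=2^{-14\beta},\qquad q=2^{75\beta},\qquad
k_a=2^{a\beta}\ \ (0\le a\le\beta),\qquad
y_a=\frac{k_{a-1}}{8qx}\ \ (1\le a\le\beta).
\]
A complex is \emph{$a$-thin} on a set $U$ if at most $(\varepsilon x/k_a)^{k_a}$ of its faces of size $k_a$ lie in $U$. In particular, it is $0$-thin on $U$ if it has at most $\varepsilon x$ vertices in $U$. Since $k_\beta>d$, all the complexes that occur below are $\beta$-thin on every set.

For $0\le\ell\le8\beta$, a \emph{plan of depth $\ell$} is a collection of at most $2^\ell$ disjoint sets, called parts, of total size at most $x$. Each part has a \emph{level} in $\{0,\dots,\beta\}$. An element of a part of level $a$ has weight $4^a$ if $a\ge1$, and weight $0$ if $a=0$. The total weight is required to be at most
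\[
\Phi_\ell=(3/4)^\ell\,4^\beta x .
\]
A complex \emph{obeys} the plan if all its vertices lie in the parts and it is $a$-thin on every part of level $a$. Its subcomplexes then obey the plan too.

\begin{lemma}\label{meet}
Let $\ell<8\beta$. Suppose that $K_1$ and $K_2$ obey the same plan of depth $\ell$, and that neither obeys any plan of depth $\ell+1$. Let $Z$ be a set with $|Z|\le2^{-6\beta}x$. Then there are a part $U$, of a level $a\ge1$ with $y_a\le1$, and a set $D\subseteq U\setminus Z$ with the following properties. First, $|D|\ge2^{-72\beta}x$. Second, for $Y\sim D(y_a)$, the largest common face of $K_1$ and $K_2$ inside $Y$ has expected size at least $y_a|D|/2$.
\end{lemma}

\begin{proof}
Consider $K_1$ and a part $U$ of level $a\ge1$. As long as $K_1$ is not $(a-1)$-thin on what is left of $U$, apply Lemma \ref{block} with $k=k_{a-1}$ to the subcomplex induced there, and remove the resulting set $X$. Call the removed sets \emph{blocks}. They are disjoint, and each has at least $\varepsilon^2x/30\ge2^{-33\beta}x$ elements. So all the parts together contain at most $2^{33\beta}$ blocks. Let $W_1$ be their union and $w$ its weight.

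Split each part $U$ of level $a\ge1$ into $U\cap W_1$, of level $a$, and $U\setminus W_1$, of level $a-1$. Keep the parts of level $0$. The complex $K_1$ satisfies all the resulting thinness conditions, and there are at most $2^{\ell+1}$ parts. The new total weight is at most $w+(\Phi_\ell-w)/4$. By hypothesis it must exceed $\Phi_{\ell+1}=3\Phi_\ell/4$, so $w>2\Phi_\ell/3$.

Define $W_2$ from $K_2$ in the same way. Then $W_1\cap W_2$ has weight more than $\Phi_\ell/3$. Since $(3/4)^8>1/10$,
\[
|W_1\cap W_2|>\frac{\Phi_\ell}{3\cdot4^\beta}\ge\frac{x}{3\cdot10^\beta}\ge2\cdot2^{-6\beta}x .
\]
There are at most $2^{66\beta}$ pairs consisting of a block $X_1$ of $K_1$ and a block $X_2$ of $K_2$. For one of them, $D=(X_1\cap X_2)\setminus Z$ has at least $2^{-72\beta}x$ elements. These two blocks lie in the same part; let $a$ be its level.

The set $Y\sim D(y_a)$ is distributed as the intersection of $D$ with a sample from $X_j(y_a)$, and $\operatorname{def}_{K_j}$ is monotone. So $\Ex\operatorname{def}_{K_j}(Y)\le2y_ax/q$ for $j=1,2$. Removing $\operatorname{def}_{K_1}(Y)+\operatorname{def}_{K_2}(Y)$ suitable elements, or fewer, from $Y$ leaves a common face. Its expected size is at least $y_a|D|-4y_ax/q\ge y_a|D|/2$.
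\end{proof}

\begin{lemma}\label{step}
Let $\ell<8\beta$ and $J=2^{162\beta+3}$. If $r$ suffices for the complexes that obey a plan of depth $\ell+1$, then $R=(2J+1)r+J$ suffices for those that obey a plan of depth $\ell$.
\end{lemma}

\begin{proof}
Suppose that $K=K(S,B,R)$ obeys a plan of depth $\ell$, and write $\B=\B(S,B,R)$. Call a complex \emph{large} if it obeys no plan of depth $\ell+1$. We describe a random descent through smaller and smaller subfamilies of $\F_S$. We then show that a successful descent solves $(S,B)$ within $R$, and that some descent is successful.

Put $m=2^{90\beta+3}$, so that $my_a=k_a/(\varepsilon x)$ for every $a\ge1$. Give $m$ coins to each element of each part of a level $a\ge1$ with $y_a\le1$. Each of these coins shows heads with probability $y_a$, and all coins are independent. An element is \emph{exhausted} when all $m$ of its coins have been used.

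Start with $(S_0,B_0)=(S,B)$. At step $i$ we have a set $S_i\supseteq S$ and a member $B_i\in\F_{S_i}\cap\B(S,B,ir)$. If $(S_i,B_i)$ is solved within $r$, stop with \emph{success}. If not, and more than $2^{-6\beta}x$ elements are exhausted, stop with \emph{failure}. Otherwise we continue as follows. It will be checked in a moment that $i\le J$, so that $(i+1)r\le R$.

The complex $K_1=K(S_i,B_i,r)$ is large, by the hypothesis on $r$. For each value $\lambda$ of $\varphi$ on $\B\cap\F_{S_i}$, let $Q_i(\lambda)$ be the complex generated by the sets
\[
G\setminus S_i\qquad\text{with }G\in\B\cap\F_{S_i}\text{ and }\varphi(G)\ge\lambda .
\]
For the least such value, $Q_i(\lambda)$ contains $K_1$ and so is large. Let $\lambda_i$ be the greatest value for which it is large, and put $K_2=Q_i(\lambda_i)$.

Both $K_1$ and $K_2$ are subcomplexes of $K$, so they obey its plan. Apply Lemma \ref{meet}, with $Z$ the set of exhausted elements, to obtain $D$. Use the next unused coin of each element of $D$, and let $Y$ be the set of elements that get heads. Let $T_i$ be a largest common face of $K_1$ and $K_2$ inside $Y$, and put $S_{i+1}=S_i\cup T_i$. Because $T_i\in K_1$, we can choose $B_{i+1}\in\B(S_i,B_i,r)$ containing $S_{i+1}$. Because $T_i\in K_2$,
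\begin{equation}\label{high}
\text{every $S_{i+1}$-optimal member $G$ has }\varphi(G)\ge\lambda_i .
\end{equation}
All choices are made by fixed rules from the coins already used. Each completed step uses at least $2^{-72\beta}x$ coins, and there are at most $mx$ coins. So at most $2^{72\beta}m=J$ steps are completed, and the descent stops at some index $t\le J$.

Suppose that it stops with success. We claim that, for $i=t,t-1,\dots,0$, some $S_i$-optimal member lies in
\[
\B\bigl(S,B,\,(t+1)r+(t-i)(r+1)\bigr).
\]
All these radii are at most $R$. The claim holds for $i=t$ by the definition of success. Let $G$ be the member that it provides for $i+1$. If $G$ is $S_i$-optimal, there is nothing to prove. Otherwise \eqref{ax} gives an arc from $G$ to some $G'\in\F_{S_i}$, and $\varphi(G')>\lambda_i$ by \eqref{high}. Every member of $\B(S_i,G',r)$ lies in $\B$ and has value at least $\varphi(G')$. So $K(S_i,G',r)$ is a subcomplex of $Q_i(\varphi(G'))$, which is not large by the choice of $\lambda_i$. Hence $(S_i,G')$ is solved within $r$, and the claim follows. The case $i=0$ says that $(S,B)$ is solved within $R$.

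It remains to show that the descent cannot always fail. Let $F=S_t\setminus S$. This is the disjoint union of the sets $T_i$, and it is a face of $K$ because $F\subseteq B_t\setminus S$ and $B_t\in\B$. Let $U$ be a part that has coins, let $a$ be its level, and let $N_U$ be the number of its coins that get used. The coins used at each step are independent of the past. Summing the estimate of Lemma \ref{meet} over the steps therefore gives
\[
\Ex|F\cap U|\ge\tfrac12\,y_a\,\Ex N_U .
\]

For an upper bound, let $\Sigma$ be the set of elements of $U$ with at least one head among their $m$ coins, used or not. Elements belong to $\Sigma$ independently, each with probability at most $my_a=k_a/(\varepsilon x)$. Let $\nu$ be the number of faces of $K$ of size $k_a$ inside $\Sigma$. Since $K$ is $a$-thin on $U$, we have $\Ex\nu\le1$. Now $F\cap U$ is a face of $K$ inside $\Sigma$, and a face of size $f\ge k_a$ contains at least $f-k_a+1$ faces of size $k_a$. So $|F\cap U|\le k_a-1+\nu$, and $\Ex|F\cap U|\le k_a$.

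Together the two bounds give $\Ex N_U\le2k_a/y_a=2m\varepsilon x$. There are at most $2^{8\beta-1}$ parts, so the expected total number of coins used is at most $2^{-6\beta}mx$. A descent that fails uses more coins than this. Hence some descent succeeds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sys}]
Since $(3/4)^8<1/8$, we have $\Phi_{8\beta}\le2^{-\beta}x$. A complex that obeys a plan of depth $8\beta$ has at most $\Phi_{8\beta}/4$ vertices in parts of positive level, and at most $2^{8\beta}\varepsilon x=2^{-6\beta}x$ vertices in parts of level $0$. So it has at most $x/2^\beta$ vertices, and $g(x/2^\beta)$ suffices for such complexes.

Now apply Lemma \ref{step} for $\ell=8\beta-1,\dots,0$. Each application multiplies $r+1$ by at most $2J+1\le2^{167\beta}$. A complex $K(S,B,r)$ with at most $x$ vertices obeys the plan of depth $0$ whose only part is its vertex set, with level $\beta$. This proves \eqref{rec}.

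Applying \eqref{rec} $\lfloor(\log n)/\beta\rfloor+1$ times, starting from $x=n$, gives $g(n)\le2(2^\beta n)^{1336\beta}$. The complex $K(\emptyset,B,g(n))$ always has at most $n$ vertices, so $(\emptyset,B)$ is solved within $g(n)$ for every $B\in\F$.
\end{proof}

Two further bounds follow by applying Theorem \ref{sys} to a smaller system. First, let $B^*$ be an $\emptyset$-optimal member of the system in the proof of Theorem \ref{main}. Keep only the bases that contain $B_0\cap B^*$, and delete these common inequalities from them. The remaining sets have size at most $d'=\min(d,n-d)$ and use at most $2(n-d)$ inequalities. For $d'\ge2$ the number of pivots needed is therefore $(n-d)^{O(\sqrt{\log d'})}$.

Second, consider an LP-type problem in the sense of \cite{MSW}, of combinatorial dimension $\delta\ge2$, in which no set of constraints has value $-\infty$. Let $B_0$ be a basis, let $B^*$ be an optimal basis, and put $G=B_0\cup B^*$. Represent each basis $B\subseteq G$ by the set $G\setminus B$. Draw an arc from $B$ to a basis of $B\cup\{h\}$ for each $h\in G$ that $B$ violates. Locality gives \eqref{ax}, and $|G|\le2\delta$. So an optimal basis can be reached from $B_0$ by $\delta^{O(\sqrt{\log\delta})}$ improving basis computations, whatever the number of constraints.

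\end{document}
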